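\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\allowdisplaybreaks

\begin{document}
\begin{center}
\Large Cracks from complete damage\\ -- \\ Regularity, displacement jumps and absence of voids
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In a gradient damage model without residual stiffness, the displacement is defined only where the damage is incomplete. The existence theory says nothing about the size or shape of the remaining set. We prove that this set is a crack for the standard models with quadratic degradation and scalar displacement, in every dimension $n$ and at fixed internal length. For every local minimizer, the completely damaged set has locally finite area and lies on $C^{1,1/4}$ hypersurfaces outside a closed set of dimension at most $n-2$. The displacement is an $SBV$-function which jumps at every regular point of this set, by at least an explicit and optimal amount. The same holds for the new damage created in each step of the irreversible time-discrete evolution.

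In linear elasticity we prove a weaker statement for all elasticity tensors, degradation functions and gradient exponents $p>1$. The completely damaged set created in a time step has zero volume, and for $p>n$ its Minkowski dimension is locally less than $n$.
\end{abstract}

\noindent Keywords: complete damage, phase-field fracture, free boundary regularity, harmonic maps into cones, thin obstacle problem.

\section{Motivation}

Gradient damage models describe the degradation of a solid by a phase field $z$, which equals $1$ in sound material and $0$ where all stiffness is lost \cite{FN96}. In the form given by Ambrosio and Tortorelli \cite{AT92}, these energies are also the standard tool for computing brittle fracture \cite{BFM08}. Most of the analysis keeps a small residual stiffness; see \cite{BMR22} for regularity in that case. The displacement is then a Sobolev function, and a crack appears only in the limit of vanishing internal length.

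Complete damage models drop the residual stiffness. Rate-independent evolutions were studied in \cite{MR06,BMR09,MRZ10,Mie11} and viscoelastic ones in \cite{RR14}. In the quasi-static elastic case, control of the displacement is lost, and the evolution is usually expressed through energies and stresses. Heinemann and Kraus \cite{HK15} recovered a displacement as a local Sobolev function on the part of $\{z>0\}$ that is attached to the Dirichlet boundary. Their main difficulty is that nothing is known about $\{z=0\}$ except that it is closed. It could be a void, a fractal or a surface. For a bar, explicit solutions show that damage becomes complete at a single point, where the bar breaks \cite{PM12}.

Our aim is to determine what complete damage produces in higher dimensions. For minimizers in antiplane shear it produces a crack in the classical sense: a rectifiable set of locally finite area, across which an $SBV$ displacement jumps. The energy contains no surface term, and no scaling limit is taken. In linear elasticity we exclude voids.

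The starting point is that $|\nabla z|^2+z^2|\nabla u|^2$ is the Dirichlet integrand of a map into a cone of infinite angle, with radius $z$ and angle $u$. Complete damage means that the map hits the vertex. Ericksen's liquid crystal energy has a similar structure, and Lin and Hardt used it to bound the dimension of defect sets \cite{Lin91,HL93}. Our cone has non-positive curvature, so the theory of \cite{GS92,KS93} applies. Gromov and Schoen observed that a harmonic map into a cone of angle above $2\pi$ can send a hypersurface to the vertex; see \cite{Kuw96} for planar domains. Fine regularity results are available for trees, buildings and DM-complexes \cite{CL08,Dee21,BD25,SS26}. These targets contain a smooth totally geodesic piece of full dimension through any two adjacent cells. Wide cones do not, as explained in \cite{DM25}.

Three difficulties arise. First, the energy dissipated by damage is concave and has a kink at the vertex. It spoils the monotonicity of Almgren's frequency, as in the unstable obstacle problem \cite{MW07,ST18}, and we have to use a Weiss formula \cite{Wei99} as well. Second, a flat crack can heal partially, so the usual dichotomy between a hypersurface and the empty set fails. We prove an improvement of flatness whose linearization is a thin obstacle problem, with constants independent of the crack opening. Third, the natural bound $|\nabla u|\le C/z$ is not integrable. We need a separate estimate in regions that are almost broken. The local estimates are then summed by a covering argument of Han, Hardt and Lin \cite{HHL98}.

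Section~\ref{s:not} fixes the notation. Section~\ref{s:mod} presents the models, the results and their limitations. The proofs are given in Section~\ref{s:proof}, and three auxiliary results are collected in the appendices.

We know of no earlier result in dimension $n\ge2$ that bounds the size of the completely damaged set of a gradient damage model, or that yields a displacement of bounded variation across it.

\section{Notation}\label{s:not}

Let $n\ge2$, let $\Omega\subseteq\R^n$ be a bounded Lipschitz domain, and let $D\subseteq\partial\Omega$ with $\HH^{n-1}(D)>0$.

\medskip
\begin{tabular}{p{7em}p{29em}}
$B_r(x)$, $B_r$ & \textit{open balls with centers $x=(x',x_n)$ and $0$}\\
$(a)^+$, $\fint$ & \textit{$\max\{a,0\}$ and the mean value}\\
$H^1_D$ & \textit{functions in $H^1(\Omega)$ with zero trace on $D$}\\
$\epsilon(u)$, $f_{,z}$ & \textit{symmetric gradient of $u$ and partial derivative of $f$}\\
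$J_u$, $u^\pm$ & \textit{jump set and one-sided traces, see \cite{AFP00}}\\
$\dim$ & \textit{Hausdorff dimension}
\end{tabular}
\medskip

\noindent Differential inequalities are meant in the sense of distributions.

Let $X$ be the set of pairs $(u,z)\in\R\times[0,\infty)$, with all points $(u,0)$ identified, and with the metric
\[
d\big((u,z),(\tilde u,\tilde z)\big)^2=z^2+\tilde z^2-2z\tilde z\cos\min\{|u-\tilde u|,\pi\}.
\]
The length element is $\mathrm dz^2+z^2\mathrm du^2$. The convex subsets $X_M=\{|u|\le M\}$ are complete CAT(0) spaces \cite[II.3.14]{BH99}. The map $(u,z)\mapsto(zu,z)$ is bi-Lipschitz from $X_M$ onto a convex sector of $\R^2$. The functions
\[
\Psi:=ze^{iu},\qquad \phi_c:=z\cos\min\{|u-c|,\pi\}\quad(c\in\R)
\]
are $1$-Lipschitz on $X$. Indeed, $\phi_c$ is the limit of $R-d(\cdot,(c,R))$ as $R\to\infty$.

A \emph{state} is a pair $q=(u,z)$ with $u\in L^\infty$, $z\ge0$ and $z,zu\in H^1_\loc$. We put
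\[
z\nabla u:=\nabla(zu)-u\nabla z,\qquad |\nabla q|^2:=|\nabla z|^2+|z\nabla u|^2,\qquad K:=\{z=0\}.
\]
The values of $u$ on $K$ play no role. We write $\Psi$ and $\phi_c$ also for their compositions with $q$.

Let $\xi\in\R^n\setminus\{0\}$ and $a^+-a^-\ge\pi$. The \emph{flat state} with parameters $(\xi,a^+,a^-)$ is
\[
P(x)=L(\xi\cdot x),\qquad\text{where } L(t):=(a^\pm,|t|)\ \text{ for }\pm t\ge0 .
\]
The curve $L$ is a geodesic line in $X$, and $\phi_{a^\pm}(L(t))=\pm t$.

\section{Modeling and main results}\label{s:mod}

\subsection{Classical formulation}

In the region $\{z>0\}$, the model of \cite{HK15} reads
\begin{gather*}
\dv\big(g(z)\mathbb C\epsilon(u)\big)=0,\\
\beta\partial_tz-\dv(|\nabla z|^{p-2}\nabla z)+\tfrac12g'(z)\mathbb C\epsilon(u):\epsilon(u)+\psi'(z)+\partial I_{(-\infty,0]}(\partial_tz)\ni0 .
\end{gather*}
Here $\mathbb C$ is symmetric and positive definite, and the potential $\psi\in C^{1,1}([0,1])$ includes the activation threshold. We allow any $p>1$ and any continuous non-decreasing $g$ with $g(0)=0$. We assume
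\begin{equation}\label{e:psi}
\psi'(0)\le0\le\beta,\qquad\text{with at least one inequality strict.}
\end{equation}

Consider an implicit time step of length $\tau$ with residual stiffness $\varepsilon>0$. It starts from a profile $\zeta\in W^{1,p}(\Omega)$ with $0\le\zeta\le1$, and it minimizes
\begin{equation}\label{e:el}
\int_\Omega\Big(\frac12(g(z)+\varepsilon)\mathbb C\epsilon(u):\epsilon(u)+\frac1p|\nabla z|^p+f(x,z)\Big)\,\mathrm dx
\end{equation}
subject to $u-b\in H^1_D$ and $0\le z\le\zeta$. The datum $b$ is Lipschitz, and
\begin{equation}\label{e:f}
f(x,z)=\psi(z)+\frac{\beta}{2\tau}(z-\zeta(x))^2 .
\end{equation}

In antiplane shear, $u$ is scalar. For $g(z)=z^2$, $p=2$ and $\varepsilon=0$, the energy becomes
\begin{equation}\label{e:F}
\mathcal F(q)=\int\Big(\frac12z^2|\nabla u|^2+\frac12|\nabla z|^2+f(x,z)\Big)\,\mathrm dx .
\end{equation}
The choices $\psi=\alpha(1-z)$ and $\psi=\alpha(1-z)^2$ with $\alpha>0$ give the models known as AT1 and AT2.

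\subsection{Weak formulation and justification}

On an open set $U\subseteq\R^n$ we consider continuous potentials $f:U\times[0,\infty)\to\R$ such that
\begin{equation}\tag{A}
|f_{,z}|\le\Lambda,\qquad f_{,z}\in C^{0,1/2}_\loc\big(U\times[0,\infty)\big),\qquad f_{,z}(x,0)<0\ \text{ for all }x\in U .
\end{equation}

\begin{definition}[Local minimizer]
A state is a \emph{minimizer} in $U$ if no compactly supported modification of it, among states, lowers $\mathcal F$. It is a \emph{local minimizer} if it is a minimizer in some neighborhood of each point.
\end{definition}

\begin{definition}[Discrete evolution]\label{d:evol}
Let $z_0,b_1,b_2,\dots$ be Lipschitz on $\overline\Omega$, with $0<z_0\le1$. A \emph{discrete evolution} is a sequence of states $q_k=(u_k,z_k)$, $k\ge1$, with the following property. For $\zeta=z_{k-1}$, $b=b_k$ and $f$ as in \eqref{e:f}, the state $q_k$ minimizes $\mathcal F$ on $\Omega$ subject to $z\le\zeta$ and $z(u-b)\in H^1_D$.
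\end{definition}

The next proposition shows that these minimizers exist and arise in the degenerate limit.

\begin{proposition}[Degenerate limit]\label{p:deg}
Fix a step in Definition~\ref{d:evol}. Let $(u_\varepsilon,z_\varepsilon)$ minimize $\mathcal F+\frac\varepsilon2\int|\nabla u|^2$ subject to $u-b\in H^1_D$ and $0\le z\le\zeta$. Along a subsequence as $\varepsilon\to0$, we have $(z_\varepsilon u_\varepsilon,z_\varepsilon)\rightharpoonup(zu,z)$ in $H^1(\Omega)$, where $(u,z)$ is a minimizer for that step.
\end{proposition}

\begin{proof}
Truncation gives $|u_\varepsilon|\le\|b\|_\infty$. Hence $(z_\varepsilon u_\varepsilon,z_\varepsilon)$ is bounded in $H^1$, and its weak limits are admissible. Along a subsequence, $u_\varepsilon\to u$ a.e.\ in $\{z>0\}$, and so $z_\varepsilon\nabla u_\varepsilon\rightharpoonup z\nabla u$ in $L^2(\{z>0\})$. Thus $\mathcal F$ is lower semicontinuous along the sequence.

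For an admissible state $(\tilde u,\tilde z)$, put $u^\delta=b+\tilde z(\tilde u-b)/\max\{\tilde z,\delta\}\in b+H^1_D$. Then
\[
|\tilde z\nabla u^\delta-\tilde z\nabla\tilde u|\le C\big(1+|\nabla\tilde z|+|\tilde z\nabla\tilde u|\big)\mathbf 1_{\{0<\tilde z<\delta\}}\to0\quad\text{in }L^2 .
\]
Compare $(u_\varepsilon,z_\varepsilon)$ with $(u^\delta,\tilde z)$, and let first $\varepsilon\to0$ and then $\delta\to0$.
\end{proof}

\subsection{Main results}

\begin{theorem}[Complete damage is a crack]\label{t:main}
Let $f$ satisfy {\rm(A)}, and let $(u,z)$ be a local minimizer in $U$.
\begin{enumerate}
\item \emph{Regularity:} The functions $z$ and $zu$ are locally Lipschitz, and $u,z\in C^1(U\setminus K)$.
\item \emph{Size:} For each compact $U'\subset U$ there are $C,r_0>0$ such that
\[
\HH^{n-1}(K\cap B_r(x))+\int_{B_r(x)\setminus K}|\nabla u|\le Cr^{n-1}\qquad(x\in U',\ r\le r_0).
\]
Moreover, $u\in SBV_\loc(U)$.
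\item \emph{Shape:} There is a relatively closed set $S\subseteq K$ with $\dim S\le n-2$, which is discrete if $n=2$. Near each $y\in K\setminus S$, the set $K$ is contained in a $C^{1,1/4}$ hypersurface, and
\[
z(x)=|\xi_y\cdot(x-y)|+O(|x-y|^{5/4})\quad\text{with }\xi_y\ne0 .
\]
\item \emph{Opening:} We have $K\setminus S\subseteq J_u\subseteq K$, and $|u^+-u^-|\ge\pi$ on $K\setminus S$. Near each point of $K\setminus S$ where this inequality is strict, $K$ is a $C^{1,1/4}$ hypersurface.
\end{enumerate}
\end{theorem}

\begin{theorem}[Irreversible evolution]\label{t:evol}
Assume \eqref{e:psi}, and let $(u_k,z_k)$ be a discrete evolution. Then $z_k$ is locally H\"older continuous, and $K_k=\{z_k=0\}$ is relatively closed in $\Omega$ and countably $\HH^{n-1}$-rectifiable. Theorem~\ref{t:main} applies to $(u_k,z_k)$ near every point of $K_k\setminus K_{k-1}$. In particular, $u_k\in SBV_\loc(\Omega\setminus K_{k-1})$. In Proposition~\ref{p:deg}, the displacements $u_\varepsilon$ converge in $L^2$ on the whole of $\Omega$.
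\end{theorem}

\begin{theorem}[No voids in linear elasticity]\label{t:el}
Assume \eqref{e:psi}, and let $\zeta$ be continuous. Let $(u_\varepsilon,z_\varepsilon)$ minimize \eqref{e:el}, and suppose that $z_\varepsilon\rightharpoonup z$ in $W^{1,p}(\Omega)$ along a sequence $\varepsilon\to0$. Then $\{x\in\Omega: z(x)=0<\zeta(x)\}$ has Lebesgue measure zero. If $p>n$, each compact subset of this set has upper Minkowski dimension less than $n$.
\end{theorem}

For $p>n$, the range treated in \cite{HK15}, all profiles are continuous. Theorem~\ref{t:el} then applies to every time step.

\begin{remark}[Cracks occur, and $\pi$ is optimal]
On a cylinder $\Omega'\times(-1,1)$, prescribe $(u,z)=(\pm a,1)$ at the two ends, with $2a>\pi$. Geodesics in $X$ are unique, so the only minimizer for $f=0$ is the flat state $(\pm a,|x_n|)$. As $\Lambda\to0$, minimizers converge to it, locally uniformly by \eqref{e:lip}. By Proposition~\ref{p:flat}, they have a crack with opening close to $2a$.

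In physical units, the density $\frac\mu2z^2|\nabla u|^2+\frac{G_c\ell}{2}|\nabla z|^2+f$ has the minimal opening $\pi\sqrt{G_c\ell/\mu}$.
\end{remark}

\begin{remark}[What is not proved]\leavevmode
\begin{enumerate}
\item All results are interior results. Near points where the opening equals $\pi$, we do not describe the boundary of $K$ within its hypersurface.
\item The estimates are not uniform as $\tau\to0$, and Theorem~\ref{t:el} has no analogue for all time-continuous solutions. Take $g(z)=z$, $\psi=0$, $\beta>0$, $D=\partial\Omega$ and an affine datum with nonzero strain. Then there is a spatially constant solution $z=(1-ct)^+$.
\item We do not know whether the bound $\dim K\le n-1$ holds in linear elasticity. The vectorial system has other singularities. For Lam\'e constants $\lambda,\mu>0$ and a suitable $A$, the pair $u=Ax/|x|$, $z=|x|^{(\lambda+2\mu)/(2\lambda)}$ solves $\dv(z^2\mathbb C\epsilon(u))=0$ and $\Delta z=z\,\mathbb C\epsilon(u):\epsilon(u)$ away from the origin. This $z$ is not Lipschitz if $\lambda>2\mu$.
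\end{enumerate}
\end{remark}

\section{Proof of the main results}\label{s:proof}

\subsection{Preliminaries}

In this subsection we only use that $f_{,z}$ is continuous and that $|f_{,z}|\le\Lambda$. If $q$ is a minimizer, then so is the rescaled state
\begin{equation}\label{e:scale}
y\mapsto\big(u(x+ry),\,z(x+ry)/m\big)
\end{equation}
for the potential $r^2m^{-2}f(x+ry,mz)$. The constant $\Lambda$ is replaced by $\Lambda r^2/m$.

\subsubsection{Lipschitz estimate}

\begin{lemma}\label{l:camp}
Let $\zeta\in H^1(B_r)$, or let $\zeta\equiv\infty$ and $\nabla\zeta:=0$. Suppose that $q$ minimizes $\mathcal F$ on $B_r$ among the states with the same trace and with $z\le\zeta$. Then $A(r):=(\fint_{B_r}|\nabla q|^2)^{1/2}$ satisfies
\[
A(r/2)\le A(r)+C\Lambda r+C\Big(\fint_{B_r}|\nabla\zeta|^2\Big)^{1/2},\qquad C=C(n).
\]
\end{lemma}

\begin{proof}
Let $\bar q=(\bar u,\bar z)$ be the harmonic replacement from Theorem~\ref{t:KS}, and put $Y=\int_{B_r}(|\nabla q|^2-|\nabla\bar q|^2)$. The state $(\bar u,\min\{\bar z,\zeta\})$ is admissible, and $|\min\{\bar z,\zeta\}-z|\le d(q,\bar q)$. Minimality, Poincar\'e's inequality and \eqref{e:KS} give
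\[
Y\le\int_{B_r}|\nabla\zeta|^2+2\Lambda\int_{B_r}d(q,\bar q)\le\int_{B_r}|\nabla\zeta|^2+C\Lambda r^{n/2+1}Y^{1/2}.
\]
Hence $Y\le C\int_{B_r}|\nabla\zeta|^2+C\Lambda^2r^{n+2}$. Since $|\nabla\bar q|^2$ is subharmonic, its mean over $B_{r/2}$ is at most $A(r)^2$. By \eqref{e:KS}, $\int_{B_r}(|\nabla q|-|\nabla\bar q|)^2\le4Y$. The triangle inequality in $L^2(B_{r/2})$ proves the claim.
\end{proof}

Iterating the lemma shows that minimizers are locally Lipschitz. The variation $z\to z(1+t\eta)$ gives
\begin{equation}\label{e:outer}
\int\big(\eta|\nabla q|^2+z\nabla z\cdot\nabla\eta+\eta zf_{,z}\big)=0 .
\end{equation}
Put $m(x,r):=\sup_{B_r(x)}z$. We omit the center when it is fixed. Choosing for $\eta$ the square of a cut-off function and applying the lemma, we obtain
\begin{align}
\fint_{B_r}|\nabla q|^2&\le C\big(r^{-2}m(2r)^2+\Lambda m(2r)\big),\label{e:cacc}\\
\|\nabla q\|_{L^\infty(B_r)}&\le C\big(r^{-1}m(4r)+\Lambda r\big).\label{e:lip}
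\end{align}

\subsubsection{Sub- and supersolutions}

\begin{lemma}\label{l:sub}
A minimizer satisfies $\Delta\Psi=f_{,z}e^{iu}$ in $\{z>0\}$. In the whole domain, and for every $c\in\R$,
\[
\Delta\phi_c\le\Lambda,\qquad \Delta(\phi_c)^+\ge-\Lambda,\qquad \Delta z\ge-\Lambda .
\]
\end{lemma}

\begin{proof}
In the open set $\{z>0\}$ we have $\dv(z^2\nabla u)=0$ and $\Delta z=z|\nabla u|^2+f_{,z}$. These equations combine to the equation for $\Psi$.

On $\{\phi_c>0\}$ we have $\phi_c=\operatorname{Re}(e^{-ic}\Psi)$. So the continuous function $(\phi_c)^+$ satisfies the stated inequality on its positivity set, and therefore everywhere. The same follows for $z=\sup_c(\phi_c)^+$.

For the remaining inequality, put $\rho=d(q,(c,R))$ and $s=1-t\eta$, where $0\le\eta\in C_c^\infty$ and $t>0$ is small. Let $q_t(x)$ be the point at distance $s\rho$ from $(c,R)$ on the geodesic to $q(x)$. Comparison with a Euclidean triangle gives
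\[
d(q_t(x),q_t(\tilde x))^2\le s\tilde s\,d(q(x),q(\tilde x))^2+(s-\tilde s)(s\rho^2-\tilde s\tilde\rho^2),
\]
where $\tilde s$ and $\tilde\rho$ are the values at $\tilde x$. Thus $|\nabla q_t|^2\le|\nabla q|^2+\nabla s\cdot\nabla(s\rho^2)$. The potential increases by at most $\Lambda t\eta\rho$. Minimality now yields $\Delta\rho^2\ge-2\Lambda\rho$ as $t\to0$. Insert $\rho^2=z^2+R^2-2R\phi_c$, divide by $2R$ and let $R\to\infty$.
\end{proof}

\subsection{Blow-up limits}

A \emph{limit minimizer} is a minimizer in $\R^n$, with $z\not\equiv0$, for a potential $f=-\lambda z$ with $\lambda\ge0$. In this subsection, $q$ is either a minimizer in $U$ under (A), or a limit minimizer with $\lambda=0$. In the second case we take $\Lambda=0$. Limit minimizers with $\lambda>0$ satisfy (A). We fix a compact set $U'$ in the domain.

\begin{lemma}[Non-degeneracy]\label{l:nd}
Under {\rm(A)}, there is $c>0$ such that $m(x,r)\ge cr^2$ for $x\in U'$ and small $r$.
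\end{lemma}

\begin{proof}
Take $x=0$, and suppose that $m(r)\le\delta r^2$ with $\delta\le1$. Let $\eta$ be a cut-off function with $\eta=0$ in $B_{r/4}$ and $\eta=1$ near the complement of $B_{r/2}$. Replace $q$ by $(u,\eta z)$ outside $B_{r/4}$, and by $(0,t(r^2/16-|x|^2))$ inside $B_{r/4}$.

For small $r$, we have $f_{,z}\le-c_0<0$ on the relevant range. By \eqref{e:cacc}, the energy changes by at most $(C\delta+Ct^2-c_1t)r^{n+2}$, where $c_1>0$. This is negative if we choose first $t$ and then $\delta$ small.
\end{proof}

We now fix a center, take it as the origin, and set
\begin{gather*}
\mathcal D(r)=\int_{B_r}|\nabla q|^2,\qquad H(r)=\int_{\partial B_r}z^2,\qquad I(r)=\int_{\partial B_r}zz_r,\\
Q_\sigma(r)=\int_{\partial B_r}\Big((z_r-\sigma z/r)^2+z^2u_r^2\Big).
\end{gather*}
Identity \eqref{e:outer} and radial variations of the independent variable give, for a.e.\ $r$,
\begin{equation}\label{e:poho}
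I=\mathcal D+\int_{B_r}zf_{,z},\qquad
\mathcal D'=\frac{n-2}r\mathcal D+2Q_0-\frac2r\int_{B_r}f_{,z}\,x\cdot\nabla z .
\end{equation}
Also, $H'=\frac{n-1}rH+2I$. Put $h=(\fint_{\partial B_r}z^2)^{1/2}$. Where $h>0$, define
\[
N=\frac{rI}H=\frac{rh'}h,\qquad \omega=\frac{\Lambda r^2}h,\qquad\text{so that}\quad r\omega'=(2-N)\omega .
\]
We set $\omega=\infty$ where $h=0$. From $\Delta z\ge-\Lambda$ we get
\begin{equation}\label{e:mh}
\fint_{B_r}z+m(r/2)\le C(h+\Lambda r^2).
\end{equation}

\begin{lemma}[Frequency and doubling]\label{l:freq}
There is $\omega_0(n)>0$ such that, wherever $\omega\le\omega_0$,
\begin{equation}\label{e:N}
N\ge-\tfrac12,\qquad \Big|N'-\frac{2rQ_N}H\Big|\le C(n)\,\frac{\omega(1+N)}r .
\end{equation}
For centers $x\in U'$ and small $r$, the frequency $N$ is uniformly bounded on $\{\omega\le\omega_0\}$, and $0<m(x,2r)\le Cm(x,r)$.
\end{lemma}

\begin{proof}
Let $\omega\le\omega_0\le1$. By \eqref{e:poho} and \eqref{e:mh}, we have $r\mathcal D/H=N+O(\omega)$. For small $\omega_0$, this gives $N\ge-\frac12$ and $r\mathcal D/H\le C(1+N)$. Next, $I'=\frac{n-2}rI+2Q_0+E$, where
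\[
|E|\le C\Lambda\big(r^{n-1}h+r^{n/2}\mathcal D^{1/2}\big)\le C\Lambda r^{n-1}h(1+N).
\]
Since $Q_N=Q_0-I^2/H$, we find $N'=(2rQ_N+rE)/H$. This proves \eqref{e:N}.

Suppose that $\omega\le\omega_1\le\omega_0$ and $|N-2|\ge\delta$ on an interval $[r_1,r_2]$. Then $\int_{r_1}^{r_2}\omega\,\mathrm dr/r\le\omega_1/\delta$, by the equation for $\omega'$. Hence
\begin{equation}\label{e:am}
1+N(r_1)\le e^{C\omega_1/\delta}\,(1+N(r_2)).
\end{equation}

Fix a radius $R$ such that the balls $B_{2R}(x)$, $x\in U'$, lie in the domain. If $\Lambda=0$, take $R$ so large that $h(R)$ is bounded below uniformly in $x$. Suppose that $r_1<R$, $\omega(r_1)\le\omega_0$ and $1+N(r_1)>4e^{C\omega_0}$. As $r$ increases from $r_1$, the function $\omega$ does not increase while $N\ge3$. By \eqref{e:am}, $N$ stays above $3$ up to $r=R$. Hence $\omega(R)\le\omega_0$. So $h(R)$ is bounded below and $N(R)$ is bounded above. Now \eqref{e:am} bounds $N(r_1)$.

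It follows that $\hat h=\max\{h,\Lambda r^2/\omega_0\}$ is positive and satisfies $r\hat h'\le C\hat h$. By \eqref{e:mh} and Lemma~\ref{l:nd},
\[
m(2r)\le C\hat h(4r)\le C\hat h(r)\le Cm(r).
\]
The same bounds show that $m(r)>0$.
\end{proof}

\begin{lemma}[Compactness]\label{l:comp}
Let $x_j\in U'$ and $r_j\to0$, and let $q_j$ be the rescalings \eqref{e:scale} with $m=m_j:=m(x_j,r_j)$. A subsequence converges locally uniformly to a limit minimizer. Its constant $\lambda$ vanishes if and only if $\Lambda r_j^2/m_j\to0$ along the subsequence.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:nd}, $\Lambda r_j^2/m_j$ is bounded. By doubling and \eqref{e:lip}, the pairs $Z_j=(z_ju_j,z_j)$ are locally uniformly Lipschitz. So a subsequence converges to some $Z=(zu,z)$ with $\sup_{B_1}z=1$.

Along a further subsequence, either $\Lambda r_j^2/m_j\to0$, or this quantity has a positive limit, $m_j\to0$ and $x_j$ converges. The derivatives of the rescaled potentials converge locally uniformly to a constant $-\lambda$. We have $\lambda=0$ in the first case and $\lambda>0$ in the second.

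Let a competitor agree with the limit outside $B_R$. In $B_{R+s}\setminus B_R$, join it to $q_j$ by a convex combination of $Z$ and $Z_j$. For large $j$, this costs at most $C|B_{R+s}\setminus B_R|$. The energy is lower semicontinuous, as in Proposition~\ref{p:deg}. Letting $j\to\infty$ and then $s\to0$ proves that the limit is a minimizer.
\end{proof}

If $x_j=y\in K$ for all $j$, we call the limit a \emph{tangent} at $y$. A state is \emph{homogeneous of degree} $\sigma$ if $Z=(zu,z)$ satisfies $x\cdot\nabla Z=\sigma Z$.

\begin{lemma}\label{l:hom}
Every tangent is homogeneous. A tangent that depends on only one variable is flat.
\end{lemma}

\begin{proof}
Take $y=0$. It suffices to find $\sigma$ such that the rescalings satisfy
\begin{equation}\label{e:hom}
\int_{B_b\setminus B_a}\Big((x\cdot\nabla z_j-\sigma z_j)^2+(z_j\,x\cdot\nabla u_j)^2\Big)\to0\qquad(0<a<b).
\end{equation}

\emph{Case 1: $\omega(r)\to0$ as $r\to0$.} By \eqref{e:am}, on intervals $[r_1,r_2]$ close to $0$ the frequency cannot fall across a fixed interval of values that avoids $2$. Since $N$ is bounded, it has a limit $\sigma$ at $r=0$. Integrating \eqref{e:N} over $[ar_j,br_j]$ gives \eqref{e:hom}.

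\emph{Case 2: $\limsup_{r\to0}\omega(r)>0$.} Then (A) holds. Choose $\omega_1\le\omega_0$ with $\frac{11}4e^{8C\omega_1}<\frac{23}8$, where $C$ is the constant in \eqref{e:am}.

Suppose that $\omega(r_2)\le\omega_1$ and $N(r_2)\le\frac74$ for some $r_2$. By \eqref{e:am} and a continuity argument, we then have $N\le\frac{15}8$ and $\omega(r)\le\omega_1(r/r_2)^{1/8}$ for all $r\le r_2$. This is excluded in the present case. Therefore $r^{-7/4}\max\{h,\Lambda r^2/\omega_1\}$ is non-decreasing. By \eqref{e:mh} and \eqref{e:lip}, we get $z+r|\nabla z|\le Cr^{7/4}$ in $B_r$.

Put $\lambda_0=-f_{,z}(0,0)$ and
\[
W(r)=r^{-n-2}\int_{B_r}\big(|\nabla q|^2-2\lambda_0z\big)-2r^{-n-3}H(r).
\]
From \eqref{e:poho} we compute
\[
W'=2r^{-n-2}Q_2-2r^{-n-3}\int_{B_r}(f_{,z}+\lambda_0)(x\cdot\nabla z-2z).
\]
Since $|f_{,z}+\lambda_0|\le Cr^{1/2}$ in $B_r$, the last term is $O(r^{-3/4})$, which is integrable. Along a sequence $r\to0$ we have $h\le Cr^2$, and there $W\ge-C$ by \eqref{e:mh}. Hence $\int_0 r^{-n-2}Q_2\,\mathrm dr<\infty$. As $m_j\ge cr_j^2$, this gives \eqref{e:hom} with $\sigma=2$.

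Finally, suppose that a tangent depends only on $x_n$. It equals $(a^\pm,c^\pm|x_n|^\sigma)$ for $\pm x_n>0$, where $c^+$ and $c^-$ are not both zero. It is Lipschitz and vanishes at $0$, so $\sigma\ge1$. Since $z''=-\lambda\le0$ where $z>0$, we get $\sigma=1$ and $\lambda=0$. Put $\vartheta=\min\{|a^+-a^-|,\pi\}$. The functions $\phi_{a^\pm}$ are superharmonic, which means that $c^\pm+c^\mp\cos\vartheta\le0$. This forces $c^+=c^-$ and $\vartheta=\pi$.
\end{proof}

\subsection{Flat cracks}

In this subsection we again use only $|f_{,z}|\le\Lambda$. All constants depend only on $n$.

\begin{lemma}[Improvement of flatness]\label{l:imp}
There are $\theta,\delta_0\in(0,1)$ and $C$ with the following property. Let $q$ be a minimizer in $B_1$ with $z(0)=0$, and let $P$ be a flat state with $\frac12\le|\xi|\le2$. Suppose that
\[
d(q,P)\le\delta\le\delta_0\ \text{ in }B_1,\qquad \Lambda\le\delta_0\delta .
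\]
Then there is a flat state $\tilde P$, whose parameters differ from those of $P$ by at most $C\delta$, such that $d(q,\tilde P)\le\theta^{5/4}\delta$ in $B_\theta$.
\end{lemma}

\begin{proof}
We argue by contradiction along a sequence with $\delta\to0$ and $\Lambda/\delta\to0$, and we omit its index. The constants $\theta$ and $C$ found below do not depend on the sequence. After a rotation, a scaling of $z$ and a shift of $u$, we have $\xi=e_n$ and $a^\pm=\pm a$, with $a\ge\pi/2$.

On compact subsets of $B_1\cap\{\pm x_n>0\}$, the functions $(e^{\mp ia}\Psi-|x_n|)/\delta$ are bounded by $1$, and their Laplacians tend to zero. So a subsequence converges to a harmonic function, which we write as $\pm(v-iw)$. Then $|v|,|w|\le1$, and locally uniformly in $\{\pm x_n>0\}$,
\begin{equation}\label{e:exp}
z=|x_n|\pm\delta v+o(\delta),\qquad u=\pm\big(a-\delta w/|x_n|\big)+o(\delta).
\end{equation}

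\emph{Step 1: $v$ is harmonic in $B_1$, and $v(0)=0$.} The functions $(\phi_a-x_n)/\delta$ and $(-\phi_{-a}-x_n)/\delta$ are bounded by $1$ and vanish at the origin. By \eqref{e:exp} and $2a\ge\pi$, both converge a.e.\ to $v$. By Lemma~\ref{l:sub}, the Laplacian of the first is at most $o(1)$, and that of the second is at least $-o(1)$. So $v$ is harmonic, and the mean value inequalities give $v(0)\le0\le v(0)$.

\emph{Step 2: expansion of $w$.} We may assume that $(a-\pi/2)/\delta\to k\in[0,\infty]$. We claim that there are numbers $s^\pm$ with
\begin{equation}\label{e:w}
|s^\pm|\le C,\qquad s^++s^-\le2k,\qquad \big|w-s^\pm|x_n|\big|\le C|x|^{3/2}\ \text{ in }B_{1/4}\cap\{\pm x_n>0\}.
\end{equation}

Suppose that $c$ has distance at least $\pi/2$ from both $a$ and $-a$. Then $(\phi_c)^+$ vanishes on $P$, so $0\le(\phi_c)^+/\delta\le1$. By Lemma~\ref{l:sub} and Caccioppoli's inequality, $(\phi_c)^+/\delta$ is bounded in $H^1_\loc(B_1)$. For $c=\pm(a+\pi/2)$, its limit is $(-w)^+\mathbf 1_{\{\pm x_n>0\}}$. Hence $(-w)^+$ has zero trace on $\{x_n=0\}$ from either side.

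Let $k=\infty$, and take $c=\pm(a-\pi/2)$. On compact subsets of $\{\pm x_n<0\}$ we have $|u-c|\ge2a-\pi/2-O(\delta)>\pi/2$. The limit is therefore $(w)^+\mathbf 1_{\{\pm x_n>0\}}$. So both traces of $w$ vanish, and \eqref{e:w} follows by odd reflection.

Let $k<\infty$. Then $\phi_0/\delta$ is bounded and converges a.e.\ to $\bar w:=w-k|x_n|$. By Lemma~\ref{l:sub}, $\bar w\in H^1_\loc(B_1)$ is superharmonic and $(\bar w)^+$ is subharmonic. Since $\phi_0(0)=0$, we also have $\fint_{B_r}\bar w\le0$ for all $r<1$.

The lower semicontinuous representative of $\bar w$ is thus harmonic in the open set $\{\bar w>0\}$. It is also harmonic off $\{x_n=0\}$, and its trace there is non-negative. So $\bar w$ solves the thin obstacle problem with zero obstacle. Its odd part is harmonic, and its even part solves the Signorini problem. By \cite{AC04} (see also \cite[Chapter~9]{PSU12}), the $C^{1,1/2}$ norm of $\bar w$ on each closed half of $B_{1/2}$ is at most $C\|\bar w\|_{L^\infty(B_1)}\le C(1+k)$.

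It follows that $\bar w(0)=0$ and that the tangential gradient of $\bar w$ vanishes at $0$. Let $s^\pm$ be the one-sided derivatives of $w$ at $0$ in the directions $\pm e_n$. Superharmonicity gives $s^++s^-\le2k$. This proves \eqref{e:w} if $k\le8(n+1)$.

For larger $k$, let $y_n=0$ and $|y|\le\frac12$. The function $32(|x'-y'|^2-nx_n^2)$ is superharmonic, and it is non-negative on $\{x_n=0\}$. On $\partial B_{1/4}(y)$ it is at least $1-k|x_n|\ge\bar w$. By comparison, $\bar w(y)=0$. So $w$ vanishes on $B_{1/2}\cap\{x_n=0\}$, and reflection gives \eqref{e:w} with a constant independent of $k$.

\emph{Step 3: the new flat state.} Define $\tilde P=\tilde L(\tilde\xi\cdot x)$ by
\[
\tilde\xi=e_n+\delta\nabla v(0),\qquad \tilde a^-=-a+\delta s^-,\qquad \tilde a^+=\max\{a-\delta s^+,\ \tilde a^-+\pi\}.
\]
Since $s^++s^-\le2k$, we have $\tilde a^+=a-\delta s^++o(\delta)$. In $B_1$ we have $d(q,\tilde P)\le C\delta$. By \eqref{e:exp}, Steps 1 and 2, and dominated convergence,
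\begin{equation}\label{e:L1}
\fint_{B_{2\theta}}d(q,\tilde P)\le\big(C\theta^{3/2}+o(1)\big)\delta\qquad(\theta\le\tfrac18).
\end{equation}

To turn this into a uniform bound, note that
\[
\rho:=\dist(q,\tilde L(\R))=\sup\big\{(\phi_c)^+:\ |c-\tilde a^+|\ge\pi/2,\ |c-\tilde a^-|\ge\pi/2\big\}.
\]
Indeed, both sides equal $z\sin\min\{|u-\tilde a^+|,|u-\tilde a^-|,\pi/2\}$. By Lemma~\ref{l:sub}, the function
\[
G:=\max\big\{\rho,\ \tilde\xi\cdot x-\phi_{\tilde a^+},\ -\tilde\xi\cdot x-\phi_{\tilde a^-}\big\}
\]
satisfies $\Delta G\ge-\Lambda$. Each $\phi_c$ is $1$-Lipschitz, so $G\le d(q,\tilde P)$.

Conversely, let $\tilde L(t)$ be the point of the line nearest to $q(x)$. Then $|\phi_{\tilde a^\pm}\mp t|\le\rho$, which gives $|\tilde\xi\cdot x-t|\le2G$. Hence $d(q,\tilde P)\le3G$. The mean value inequality for $G$ and \eqref{e:L1} now yield $\sup_{B_\theta}d(q,\tilde P)\le(C\theta^{3/2}+o(1))\delta$. Choosing $\theta$ with $C\theta^{1/4}\le\frac12$ gives the contradiction.
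\end{proof}

\begin{proposition}[Regularity near a flat state]\label{p:flat}
There are $\delta_1>0$ and $C$ with the following property. Let $q$ be a minimizer in $B_4$, and let $P$ be the flat state with parameters $(e_n,a^+,a^-)$. Suppose that $d(q,P)\le\delta\le\delta_1$ in $B_4$ and that $\Lambda\le\delta$.
\begin{enumerate}
\item For each $y\in K\cap B_2$ there is a flat state $P_y$, with parameters $(\xi_y,a_y^+,a_y^-)$ within $C\delta$ of those of $P$, such that $d(q(x),P_y(x-y))\le C\delta|x-y|^{5/4}$ in $B_4$.
\item The set $K\cap B_2$ lies in the graph $\Gamma$ of a function on $\R^{n-1}$ with $C^{1,1/4}$ norm at most $C\delta$.
\item We have $\int_{B_1\setminus K}|\nabla u|\le C$.
\item If $a^+-a^->\pi+C\delta$, then $K\cap B_1=\Gamma\cap B_1$.
\end{enumerate}
\end{proposition}

The set $K$ may be empty in this proposition.

\begin{proof}
(i) Since $|y_n|\le\delta$, Lemma~\ref{l:imp} applies in $B_1(y)$ with $C\delta$ in place of $\delta$. Under the rescaling \eqref{e:scale} with $r=m=\theta$, the flatness is multiplied by $\theta^{1/4}$ and $\Lambda$ by $\theta$. So the lemma can be iterated, and the parameters converge geometrically. For $|x-y|\ge1$, the estimate follows from the hypothesis.

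(ii) Let $y,\tilde y\in K\cap B_2$ and $r=|y-\tilde y|$. By (i), $|\xi_y\cdot(\tilde y-y)|\le C\delta r^{5/4}$. Comparing $P_y$ and $P_{\tilde y}$ on $B_r(y)\cap B_4$ gives $|\xi_y-\xi_{\tilde y}|\le C\delta r^{1/4}$. Whitney's extension theorem \cite[Chapter~VI]{Ste70} provides $\Gamma$, with normal $\xi_y$ at $y$.

(iii) For $x\in B_1\setminus K$, put $\rho=\min\{\dist(x,K),\frac12\}$ and $\eta=C\delta\rho^{1/4}$. If $\rho<\frac12$, we compare $q$ with $P_y(\cdot-y)$ for a nearest point $y\in K$. Otherwise we compare it with $P$.

Rescale $B_\rho(x)$ to $B_1$, with $m=\rho$. Then $q$ is $\eta$-close to a state $L_*(l)$. Here $L_*$ is a line with angles $a_*^\pm=a^\pm+O(\delta)$, and $l$ is affine with $\nabla l=e_n+O(\delta)$. The hyperplane $\{l=0\}$ lies within $C\eta$ of the rescaled graph. The rescaled $\Psi$ has no zeros and satisfies $|\Delta\Psi|\le\eta$ in $B_1$.

Suppose first that $\dist(x,\Gamma)\ge\rho/10$. On a ball of fixed size around $0$, the function $|l|$ is affine and bounded below. There $\Psi$ is $C\eta$-close in $C^1$ to a constant multiple of $|l|$. In the original variables, this gives
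\[
|\nabla u(x)|\le C\rho^{-3/4}\le C\dist(x,\Gamma)^{-3/4}.
\]
The right-hand side is integrable over $B_1$.

Suppose next that $\dist(x,\Gamma)<\rho/10$. Then $|l(0)|\le\frac18$. The Laplacian of $\Psi(L_*(l))$ is the surface measure on $\{l=0\}$, multiplied by $|\nabla l|(e^{ia_*^+}+e^{ia_*^-})$. Testing with a fixed bump function shows that this factor is $O(\eta)$. Interior estimates then give
\[
\|e^{-ia_*^+}\Psi-l\|_{C^{1,1/2}(B_{9/10})}\le C\eta .
\]
By Lemma~\ref{l:phase}, in the original variables,
\[
\int_{B_{\rho/4}(x)}|\nabla u|\le C\rho^{n-1}\le C\,\HH^{n-1}\big(\Gamma\cap B_{\rho/4}(x)\big).
\]
Besicovitch's covering theorem completes the proof of (iii).

(iv) Suppose that $x\in(\Gamma\cap B_1)\setminus K$. Then $x$ falls under the second case above. On the rescaled segment from $-e_n/2$ to $e_n/2$, the real part of $e^{-ia_*^+}\Psi$ increases strictly and changes sign. The imaginary part is $O(\eta)$. So this curve crosses the imaginary axis exactly once, and $u$ changes by $\pm\pi+O(\eta)$. At the endpoints, $u=a^\pm+O(\delta)$. Hence $a^+-a^-\le\pi+C\delta$.
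\end{proof}

\subsection{Structure of the completely damaged set}

\begin{proof}[Proof of Theorem~\ref{t:main}]
All assertions are local, so we may assume that $q$ is a minimizer in $U$. Part (i) follows from Lemmas~\ref{l:camp} and~\ref{l:sub}.

\emph{Step 1: regular points.} Call $y\in K$ \emph{regular} if $d(q(x),P(x-y))=o(|x-y|)$ for some flat state $P$. Let $S$ be the set of all other points of $K$. We use the same terms for limit minimizers.

If some tangent at $y$ is flat, then its constant $\lambda$ is zero. By Lemma~\ref{l:comp}, Proposition~\ref{p:flat} applies to a rescaling of $q$, and so $y$ is regular.

At a regular point, the proposition applies on small scales with arbitrarily small $\delta$. Its hypotheses persist under uniform convergence of minimizers with a common bound $\Lambda$. Hence $S$ is relatively closed, and under such convergence, limits of singular points are singular.

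The proposition also gives the description of $K\setminus S$ in (iii). By its part (i), $u(y+rx)\to a_y^\pm$ as $r\to0$ whenever $\pm\xi_y\cdot x>0$. So every regular point is a jump point, with traces $a_y^\pm$. Since $u$ is continuous off $K$, part (iv) of the theorem follows from part (iv) of the proposition.

\emph{Step 2: the singular set.} We use Federer's reduction \cite[Appendix~A]{Sim83}, both for $q$ and for limit minimizers. Suppose that $\HH^s(S)>0$ for some $s>n-2$. Blow up at a point where $S$ has positive upper density for the content $\HH^s_\infty$. By Step 1, we obtain a tangent whose singular set has positive $\HH^s$ measure. It is homogeneous by Lemma~\ref{l:hom}.

Suppose that such a tangent is invariant under translations along a subspace $V$ with $\dim V\le n-2$. We choose a density point $y\notin V$ and blow up again. For the rescalings at $y$, the equation $x\cdot\nabla Z=\sigma Z$ becomes $(y+r_jx)\cdot\nabla Z_j=r_j\sigma Z_j$. So the new tangent is invariant along $V+\R y$.

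After finitely many steps, we reach a tangent that depends on one variable and has singular points. This contradicts Lemma~\ref{l:hom}. Thus $\dim S\le n-2$.

Let $n=2$, and suppose that singular points $y_j\ne y$ converge to $y\in U$. Blowing up at the scales $|y_j-y|$ gives a tangent with a singular point on the unit circle, and hence with a singular ray. This is impossible, so $S$ is discrete.

\emph{Step 3: a covering property.} Define the measure
\[
\nu(E)=\HH^{n-1}(K\cap E)+\int_{E\setminus K}|\nabla u| .
\]
Let $U''\subset U$ be a compact neighborhood of $U'$. We claim that there are $r_0$ and $C_0$ with the following property. For $x\in U''$ and $r\le r_0$, there are finitely many balls $B_{\rho_i}(y_i)$, with $y_i\in\overline{B_r(x)}$ and $\rho_i\le r/2$, such that
\begin{equation}\label{e:cover}
\sum_i\rho_i^{n-1}\le\tfrac12r^{n-1},\qquad \nu\Big(B_r(x)\setminus\bigcup_iB_{\rho_i}(y_i)\Big)\le C_0r^{n-1}.
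\end{equation}

Otherwise, this fails with $C_0=j$ for some $x_j\in U''$ and $r_j\to0$. By Lemma~\ref{l:comp}, we may assume that the rescalings $q_j$ converge to a limit minimizer $q_\infty$. By Step 2, the singular set of $q_\infty$ in $\overline{B_1}$ is compact and $\HH^{n-1}$-null. Cover it by finitely many open balls centered in it, with radii $\rho_i\le\frac12$ and $\sum\rho_i^{n-1}\le\frac12$.

Every other point of $\overline{B_1}$ has a neighborhood on which the measures $\nu_j$ of $q_j$ are uniformly bounded for large $j$. Where $z_\infty>0$, this follows from \eqref{e:lip}. At regular points, it follows from Proposition~\ref{p:flat}(ii) and (iii). By compactness, $\nu_j$ is uniformly bounded on the uncovered part of $\overline{B_1}$. This contradiction proves the claim.

\emph{Step 4: conclusion.} Start from a small ball $B_r(x)$ with $x\in U'$, and apply \eqref{e:cover} repeatedly. All centers stay within distance $2r$ of $x$, and hence in $U''$. Let $E_k$ be the union of the balls of generation $k$. Their radii satisfy $\sum\rho_i^{n-1}\le2^{-k}r^{n-1}$, and $\nu(B_r(x)\setminus E_k)\le2C_0r^{n-1}$.

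The set $\limsup_kE_k$ is $\HH^{n-1}$-null, and therefore $\nu$-null. Fatou's lemma gives $\nu(B_r(x))\le2C_0r^{n-1}$, which is the estimate in (ii). Finally, a bounded function that is $W^{1,1}$ outside a closed set of finite $\HH^{n-1}$ measure belongs to $SBV$ \cite[Proposition~4.4]{AFP00}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:evol}]
By Lemma~\ref{l:camp} and induction on $k$, we have $(\fint_{B_r(x)}|\nabla q_k|^2)^{1/2}\le C_k|\log r|^{k-1}$ for small $r$, locally uniformly in $x$. By Morrey's lemma, $z_k$ is locally H\"older continuous with every exponent below $1$.

Let $y\in K_k\setminus K_{k-1}$. There are $\kappa>0$ and a ball $B$ around $y$ in which $z_k\le\kappa/2$ and $z_{k-1}\ge\kappa$. Let $\Lambda$ bound the derivative of the potential \eqref{e:f}. Define $\tilde f$ by $\tilde f(x,0)=f(x,0)$ and
\[
\tilde f_{,z}(x,z)=f_{,z}(x,\min\{z,\kappa\})+\Lambda\min\{(2z/\kappa-1)^+,1\}.
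\]
By \eqref{e:psi}, $\tilde f$ satisfies (A) in $B$. It equals $f$ for $z\le\kappa/2$, is at least $f$ for $z\le\kappa$, and is non-decreasing for $z\ge\kappa$.

Truncating competitors at $z=\kappa$ shows that $q_k$ is a minimizer in $B$ for $\tilde f$, with no constraint. So Theorem~\ref{t:main} applies near $y$. Off $K_k$ we have $u_k\in H^1_\loc$. Since $K_0=\emptyset$, rectifiability follows by induction. In particular, $K_k$ is Lebesgue null. So the uniformly bounded functions $u_\varepsilon$ in Proposition~\ref{p:deg} converge a.e.\ in $\Omega$.
\end{proof}

\subsection{Linear elasticity}

\begin{proof}[Proof of Theorem~\ref{t:el}]
We consider centers $x$ in a compact subset of $\{\zeta>0\}$ and radii $r\le r_0$, with $r_0$ small. Put $p'=p/(p-1)$ and $m(r)=(\fint_{B_r(x)}z^p)^{1/p}$. Define $m_\varepsilon$ in the same way from $z_\varepsilon$. Then $m_\varepsilon\to m$.

\emph{Step 1: two estimates.} Lowering $z$ does not increase the elastic energy. So the variation $z_\varepsilon(1-t\eta^p)$, with $t>0$ and a cut-off function $\eta$, yields
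\begin{equation}\label{e:c2}
\fint_{B_r(x)}|\nabla z_\varepsilon|^p\le C\big(r^{-p}m_\varepsilon(2r)^p+m_\varepsilon(2r)\big).
\end{equation}
By lower semicontinuity, the same bound holds for $z$.

The minimal value $E(\varepsilon)$ of \eqref{e:el} is monotone in $\varepsilon$ and bounded below. Hence
\begin{equation}\label{e:res}
\frac\varepsilon4\int_\Omega\mathbb C\epsilon(u_\varepsilon):\epsilon(u_\varepsilon)\le E(\varepsilon)-E(\varepsilon/2)\to0 .
\end{equation}

\emph{Step 2: non-degeneracy.} Take $x=0$, and let $\eta$ be as in Lemma~\ref{l:nd}. Fix a nonzero function $0\le\varphi\in C_c^\infty(B_{1/8})$. Let $\chi$ be a cut-off function supported in $B_{r/4}$ with $\chi=1$ on $B_{r/8}$. Let $R_\varepsilon$ be the infinitesimal rigid motion closest to $u_\varepsilon$ in $L^2(B_{r/4})$. For small $r$ and $t\le1$, the pair
\[
\tilde z=\eta z_\varepsilon+tr^{p'}\varphi(\cdot/r),\qquad \tilde u=u_\varepsilon-\chi(u_\varepsilon-R_\varepsilon)
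\]
is admissible.

In $B_{r/8}$, the displacement $\tilde u$ is rigid. In $B_{r/4}\setminus B_{r/8}$, we have $\tilde z=0$. By the Korn--Poincar\'e inequality and \eqref{e:res}, the elastic energy therefore increases by at most $o(1)$ as $\varepsilon\to0$.

By \eqref{e:psi}, $f_{,z}\le-c<0$ on the range of the added bump. Write $m(r)=\delta r^{p'}$. Minimality and \eqref{e:c2} give, in the limit,
\[
0\le C(\delta^p+\delta)+Ct^p-ct .
\]
A small fixed $t$ yields
\begin{equation}\label{e:nd2}
m(r)\ge cr^{p'}.
\end{equation}

\emph{Step 3: good scales.} Put $r_k=4^{-k}r_0$. The ratios $m(r_{k-1})/m(r_k)$ are at least $4^{-n/p}$. By \eqref{e:nd2}, their product over $1\le k\le J$ is at most $C4^{p'J}$. So for large $J$, at least half of these ratios are at most $4^{2p'+n/p+1}$.

At such a scale $r=r_k$, the estimates \eqref{e:c2} and \eqref{e:nd2} give
\[
\fint_{B_{2r}(x)}\big(z^p+r^p|\nabla z|^p\big)\le Cm(r)^p .
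\]
The Sobolev and H\"older inequalities then show that $|\{z>0\}\cap B_r(x)|\ge c|B_r|$. So no point of $\{\zeta>0\}$ is a density point of $\{z=0\}$. This proves the first assertion.

Let $p>n$. There is $y\in\overline{B_r(x)}$ with $z(y)\ge m(r)$. Morrey's inequality shows that $z>0$ in $B_{\kappa r}(y)$, for a fixed $\kappa>0$. The second assertion follows from Lemma~\ref{l:por}.
\end{proof}

\appendix

\section{Harmonic replacement}

The states on a ball $B$ with $|u|\le M$ and finite energy are exactly the $W^{1,2}$ maps into $X_M$ in the sense of \cite{KS93}, since $X_M$ is bi-Lipschitz to a convex sector. The directional energies are the squared metric speeds $(\partial_iz)^2+(z\partial_iu)^2$. So the energy density of \cite{KS93} is $|\nabla q|^2$, up to a constant factor.

\begin{theorem}[Korevaar--Schoen]\label{t:KS}
For every such state $q$, there is a state $\bar q$ with values in $X_M$ that minimizes $\int_B|\nabla\cdot|^2$ among those with the trace of $q$. The function $|\nabla\bar q|^2$ is subharmonic, $d(q,\bar q)\in H^1_0(B)$, and
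\begin{equation}\label{e:KS}
\int_B|\nabla d(q,\bar q)|^2+\int_B\big(|\nabla q|-|\nabla\bar q|\big)^2\le4\int_B\big(|\nabla q|^2-|\nabla\bar q|^2\big).
\end{equation}
\end{theorem}

\begin{proof}
Existence is \cite[Theorem~2.2]{KS93}. By \cite[Lemma~2.4.2]{KS93}, the function $d^2(\bar q,\bar q(\cdot+te_i))$ is subharmonic. Dividing by $t^2$, letting $t\to0$ and summing over $i$ shows that $|\nabla\bar q|^2$ is subharmonic.

Let $q_{1/2}$ be the pointwise midpoint of $q$ and $\bar q$. Then
\[
\int_B|\nabla q_{1/2}|^2\le\frac12\int_B\big(|\nabla q|^2+|\nabla\bar q|^2\big)-\frac14T,
\]
where $T$ is either integral on the left of \eqref{e:KS}. For the first integral, this is the convexity inequality in \cite[Section~2.2]{KS93}. For the second, it follows from $|\nabla q_{1/2}|\le\frac12(|\nabla q|+|\nabla\bar q|)$, which holds by the convexity of $d$. The minimality of $\bar q$ now gives \eqref{e:KS}.
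\end{proof}

\section{The phase of a non-vanishing function}

\begin{lemma}\label{l:phase}
There are $\eta_0(n)>0$ and $C(n)$ with the following property. Suppose that $\Psi=ze^{iu}$ has no zeros in $B_{9/10}$, with $u$ continuous, and that $\|\Psi-x_n-c\|_{C^{1,1/2}(B_{9/10})}\le\eta_0$ for a real number $c$ with $|c|\le\frac18$. Then $\int_{B_{1/4}}|\nabla u|\le C$.
\end{lemma}

\begin{proof}
Use $y=(x',\operatorname{Re}\Psi)$ as $C^{1,1/2}$ coordinates. Their range contains the cylinder $\{|y'|\le\frac13,\ |y_n|\le\frac12\}$. The part of this cylinder where $|y'|\le\frac14$ contains the image of $B_{1/4}$. In these coordinates, $\Psi=y_n+iV(y)$, where $V$ is small in $C^{1,1/2}$.

The function $V_0(y')=V(y',0)$ has no zeros, and we may assume that it is positive. Taylor's formula with a step of length $V_0^{2/3}$ gives $|\nabla V_0|\le CV_0^{1/3}$ for $|y'|\le\frac14$. Moreover, $|\Psi|\ge\frac13(|y_n|+V_0)$ and
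\[
|\Psi|^2|\nabla_yu|=|y_n\nabla V-Ve_n|\le V_0+C|y_n|V_0^{1/3}+C|y_n|^{3/2}.
\]
Hence $|\nabla_yu|\le CV_0(|y_n|+V_0)^{-2}+C|y_n|^{-2/3}$. The integral of the right-hand side in $y_n$ is bounded independently of $V_0$.
\end{proof}

\section{Mean porous sets}

The following is a form of the dimension estimate of Koskela and Rohde \cite{KR97}. We give a short proof based on the Marcinkiewicz integral.

\begin{lemma}\label{l:por}
Let $K\subset\R^n$ be compact, let $r_k=4^{-k}r_0$, and let $0<\kappa<1$. Suppose that for all large $J$ and all $x\in K$, at least half of the balls $\overline{B_{r_k}(x)}$, $1\le k\le J$, contain a point at distance at least $\kappa r_k$ from $K$. Then the upper Minkowski dimension of $K$ is less than $n$.
\end{lemma}

\begin{proof}
Let $\rho=\dist(\cdot,K)$, let $B$ be a ball containing $\{\rho\le2r_0\}$, and put
\[
F(x)=\int_B\frac{\rho(y)}{(\rho(y)+|x-y|)^{n+1}}\,\mathrm dy .
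\]
For $\varphi\ge0$ we have $\int F\varphi\le C\int_B\mathcal M\varphi$, where $\mathcal M$ is the maximal operator. Its norm on $L^{s/(s-1)}$ is at most $Cs$ \cite[Chapter~I]{Ste70}. By duality, $\|F\|_{L^s}\le Cs|B|^{1/s}$ for $s\ge2$. So $\int_Be^{cF}<\infty$ for some $c>0$.

Suppose that $\rho(x)\le r_J$, and apply the hypothesis at a nearest point of $K$. For at least $J/2$ indices $k$, we find a ball of radius $\kappa r_k/2$ on which $\kappa r_k/2\le\rho\le2r_k$ and $|x-y|\le3r_k$. The overlap of these balls is bounded in terms of $\kappa$. Hence $F(x)\ge c_\kappa J$, and $|\{\rho\le r_J\}|\le Ce^{-cc_\kappa J}$.
\end{proof}

\end{document}
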